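\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\U}{\mathscr U}
\DeclareMathOperator{\op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Isometric embedding with curvature of analytic type]{Smooth local isometric embedding of surfaces with sign changing curvature of analytic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a $C^\infty$ metric on a surface near a zero of its Gauss curvature $K$. We suppose that, in some smooth chart and up to a non-vanishing smooth factor, $K$ is real analytic. Nothing is assumed about the sign of $K$, its order of vanishing, or the number, multiplicities and contacts of the branches of $\{K=0\}$. We prove that the metric has a local $C^\infty$ isometric embedding in $\R^3$. This applies at every critical point of $K$ of finite multiplicity, hence to all germs of metrics outside a set of infinite codimension. The proof rests on energy estimates for operators of mixed type. They use frequency dependent time functions, similar to the one used by Bernardi, Bove and Petkov for effectively hyperbolic operators.
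\end{abstract}
\subjclass[2020]{Primary 53C42, Secondary 35M10, 35J96}
\keywords{Isometric Embedding, Monge--Amp\`ere Equation, Operators of Mixed Type, Energy Estimates}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation and main result}

Let $g$ be a $C^\infty$ Riemannian metric near the origin of $\R^2$. We write $|g|$ for the determinant of its matrix, $\nabla_i$ for its covariant derivatives and $K_g$ for its Gauss curvature. The disc of radius $R$ centred at $0$ is denoted by $B_R$.

\begin{defn}
The metric $g$ is locally embeddable if $g=du_1^2+du_2^2+du_3^2$ near the origin, for some $C^\infty$ real functions $u_1,u_2,u_3$.
\end{defn}

If $u$ solves the Darboux equation
\begin{equation}\label{darboux}
\det(\nabla_i\nabla_ju)=K_g\,|g|\,(1-|du|_g^2),\qquad |du|_g<1,
\end{equation}
then $g-du^2$ is a flat metric, so $g$ is locally embeddable (see \cite{HH}). The equation is elliptic where $K_g>0$ and hyperbolic where $K_g<0$.

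The question of local embeddability goes back to Schl\"afli and appears in Yau's list \cite{Y}. The answer is positive for analytic metrics and when $K_g(0)\ne0$ (see \cite{HH}). For curvature of one sign there are results of C.-S. Lin \cite{L1} and Hong and Zuily \cite{HZ} when $K_g\ge0$, and of Han, Hong and Lin \cite{HHL} when $K_g\le0$.

When the curvature changes sign, the known results depend on the shape of its zero set. A simple zero was treated by Lin \cite{L2} and Han \cite{H1}, and a change of sign of finite order across one curve by Han \cite{H2} and Khuri \cite{K1}. Khuri \cite{K2} studied non-degenerate critical points. Han and Khuri \cite{HK1}, \cite{HK2} allowed two transversal curves, and T.-Y. Lin \cite{TL} two tangent curves. Several of these theorems give embeddings of finite smoothness only.

Some restriction is necessary. Counterexamples of low regularity have long been known (see \cite{NY}). The recent preprint \cite{OA} constructs a $C^\infty$ metric which is not locally embeddable, and its curvature vanishes to infinite order at the origin. This leaves the following question.

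\medskip
{\bf Problem.} {\it Is $g$ locally embeddable when $K_g$ has a singular zero of finite multiplicity, whatever the form of the singularity?}
\medskip

To our knowledge the answer was not known even for $K_g=\re(X_1+iX_2)^3+O(|X|^4)$. We shall work with a wider class, which also allows multiple branches.

\begin{defn}
A $C^\infty$ real function $K$ is of analytic type at $0$ if, in some $C^\infty$ chart centred at $0$, it is the product of a real analytic function and a non-vanishing $C^\infty$ function.
\end{defn}

Recall that a critical point of $K$ has finite multiplicity if $\pa_1K$ and $\pa_2K$ generate an ideal of finite codimension in the ring of smooth germs.

\begin{thm}[Tougeron, see \cite{AGV}, Section 6]\label{tou}
Near a critical point of finite multiplicity, a $C^\infty$ function is a polynomial in suitable $C^\infty$ coordinates.
\end{thm}

We treat \eqref{darboux} as a special case of the equation
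\begin{equation}\label{MA}
\cF(u):=\det(\nabla_i\nabla_ju)-K\,\Phi(\cdot,u,du)=0,
\end{equation}
under two hypotheses.

\medskip
$(H_0)$ The function $\Phi$ is smooth and positive near $(0,0,0)$, and $K_g$ is a smooth multiple of $K$.

\smallskip
$(H_1)$ The function $K$ is of analytic type at $0$.
\medskip

\begin{thm}\label{main}
If $(H_0)$ and $(H_1)$ hold, then \eqref{MA} has a $C^\infty$ solution near the origin, with $u(0)$ and $du(0)$ arbitrarily small.
\end{thm}

Taking $K=K_g$ and using Theorem \ref{tou}, we obtain a positive answer to the Problem.

\begin{cor}\label{cor}
A $C^\infty$ metric whose curvature is of analytic type at $0$ is locally embeddable. In particular, this is so unless $K_g(0)=0$ and $0$ is a critical point of $K_g$ of infinite multiplicity.
\end{cor}

The excluded germs form a set of infinite codimension (see \cite{AGV}). Notice that $g$ itself is only smooth. With $g$ Euclidean and $\Phi=(1+|du|^2)^2$, Theorem \ref{main} also shows that every function of analytic type is locally the Gauss curvature of a $C^\infty$ graph.

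Some of the papers quoted above admit curvatures which are not of analytic type, and those cases are not contained in Corollary \ref{cor}. We also do not decide whether vanishing to finite order is sufficient by itself. For example, our argument does not apply to $K=X_1^2-e^{-1/X_2^2}\sin(1/X_2)$.

\subsection{Comments on the proof}

Up to a quadratic error and a change of variables, the linearization of \eqref{MA} and its adjoint have the form
\[
P=-\pa_t^2-\pa_xa\,\pa_x+c_1a\,\pa_x+c_0,
\]
where $a(t,x)$ is a non-vanishing multiple of $K$. In a sector or cusp where $a<0$, the characteristics may bounce between two branches of $\{a=0\}$ and drift slowly in $x$. For this reason we use $|x|$ as the evolution variable, and we never separate the elliptic regions from the hyperbolic ones.

The natural energy $\iint(u_t^2+|a|u_x^2)$ degenerates on $\{a=0\}$. A similar degeneracy is treated by Bernardi, Bove and Petkov \cite{BBP}. They supplement the degenerate coefficient $t$ by the time function $f=t/3+\langle\xi\rangle^{-2/3}$. Inequalities of Hardy type for $f$ recover the terms missing from the energy, and a weighted multiplier with a large parameter absorbs the errors.

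Here there is one time function $f_j=d_j+\rho$ for each complex branch of $\{a=0\}$. The function $d_j$ measures the distance to the branch, and at frequency $\lambda$ the length $\rho$ is defined by
\[
\lambda^2\rho^2f_1\cdots f_k=1 .
\]
For $a=t$ we get $f_1\asymp|t|+\lambda^{-2/3}$, as in \cite{BBP}. Lemma \ref{key} replaces their inequalities. It is a form of the uncertainty principle in the sense of \cite{F}.

To obtain smooth solutions we must show that the frequency of a trapped wave does not grow as it moves away from the origin. This amounts to a one-sided bound for $\iint xa_xu_x^2$. In Section 4 we construct a Lipschitz vector field $x\pa_x+\Gamma_0\pa_t$ which is tangent to all the branches and expands each cluster of branches at its own rate. The rates are non-negative and vary slowly, and this gives the bound in Section 5. It is here that $(H_1)$ is essential.

Several other ingredients are borrowed. Puiseux expansions were used in energy estimates for weakly hyperbolic equations by Nishitani \cite{N}. The identities \eqref{L} and \eqref{V} are of the type introduced by Friedrichs \cite{Fr} and Morawetz \cite{Mo}. The role of the frequency weight is the same as in the radial point estimates of Melrose \cite{Me}. The treatment of the residual in the linearization follows Lin \cite{L1}, \cite{L2}.

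The terms are collected in Section 6. In Section 7 we deduce an a priori estimate and a tame right inverse, and Section 8 contains the Nash--Moser iteration.

\section{The linearized operator}

If $K\equiv0$ we take $u=0$, and the case $K(0)\neq0$ is classical. We therefore assume that $K$ vanishes at $0$ to a finite order $k\ge1$. We use the chart given by $(H_1)$, with coordinates $(T,X)$. After a linear change we have $\pa_T^kK(0)\ne0$. The theorems of Weierstrass and Puiseux give
\begin{equation}\label{fac}
K=U\prod_{j=1}^k(T-\tau_j(X)),
\end{equation}
with $U$ smooth and non-vanishing. On each side of $X=0$ the $\tau_j$ are convergent series in a fractional power of $|X|$, and they are permuted by complex conjugation. Since $K$ vanishes to order $k$, we have $\tau_j=O(X)$. So the $\tau_j$ are Lipschitz, with a constant that we call $A$.

There are $0<\alpha\le1$ and $\Theta\ge2$ such that, on each side of $X=0$,
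\begin{equation}\label{pu1}
X\tau_j'=\tau_j+O(|X|^{1+\alpha}),\qquad X\tau_j''=O(|X|^\alpha).
\end{equation}
Moreover, either $\tau_i\equiv\tau_j$ or, for some $1\le\kappa_{ij}\le\Theta$,
\begin{equation}\label{pu2}
|\tau_i-\tau_j|\asymp|X|^{\kappa_{ij}},\qquad X(\tau_i-\tau_j)'=\bigl(\kappa_{ij}+O(|X|^\alpha)\bigr)(\tau_i-\tau_j).
\end{equation}

We shall study operators with smooth real coefficients of the form
\begin{equation}\label{class}
L=a_0Z^2+\pa_Xa_1K\pa_X+a_2K\pa_X+a_3Z+a_4,\qquad Z=\pa_T+\gamma\pa_X,
\end{equation}
with $a_0,a_1>0$. The formal adjoint $L^*$ has the same form, with the same $Z$, $a_0$ and $a_1$.

\begin{lem}\label{lin}
Suppose that $h=\nabla_X\nabla_Xu>0$. There is an operator $L_u$ of the form \eqref{class}, with $\gamma=-h^{-1}\nabla_T\nabla_Xu$, whose coefficients are smooth functions of the $3$-jet of $u$, such that
\begin{equation}\label{err}
\cF'(u)v=L_uv+|g|^{1/2}\pa_X\bigl(|g|^{-1/2}h^{-1}\cF(u)\,\pa_Xv\bigr).
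\end{equation}
\end{lem}

\begin{proof}
Let $(C^{ij})$ be the cofactor matrix of $(\nabla_i\nabla_ju)$. By the Ricci identity, the tensor $C^{ij}/|g|$ has divergence $-K_g\nabla^ju$. Hence $(H_0)$ gives
\[
\cF'(u)v=|g|^{1/2}\sum\pa_i\bigl(|g|^{-1/2}C^{ij}\pa_jv\bigr)+K\,L_1v,
\]
where $L_1$ has order one. It remains to insert
\[
C=h\,Z\otimes Z+h^{-1}\bigl(K\Phi+\cF(u)\bigr)\,\pa_X\otimes\pa_X. \qedhere
\]
\end{proof}

Fix a small $R>0$ and an operator $L_0$ of the form \eqref{class} on $\overline B_R$, with $\gamma(0)=0$. Let $\U$ be the set of operators \eqref{class} whose coefficients $\gamma,a_0,\dots,a_4$ are smooth and lie within $\eta_0$ of those of $L_0$ in $C^p(\overline B_R)$. We take $\eta_0$ small and $p$ large. Up to the end of Theorem \ref{apriori}, every constant involves only a fixed finite number of derivatives of the coefficients, and $p$ is chosen to exceed this number. All these constants are then uniform for $L\in\U$.

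Introduce coordinates $(t,x)$ by
\[
T=t,\qquad \pa_tX=\gamma(t,X),\qquad X|_{t=0}=x.
\]
Then $Z=\pa_t$, and $\pa_X$ is a positive multiple of $\pa_x$. Divide $L^*$ by $-a_0$, and conjugate by a positive function to remove the term in $\pa_t$. The result is
\begin{equation}\label{P}
P=P_0+c_1a\,\pa_x+c_0,\qquad P_0=-\pa_t^2-\pa_xa\,\pa_x,
\end{equation}
where $c_0,c_1$ are real and $a$ is a positive multiple of $K$.

We work in the square $Q=\{|t|\le2\delta,\ |x|\le2\delta\}$, with $\delta$ small. The coefficients are extended to $\R^2$ by means of a fixed cut-off. Put
\[
r=(t^2+x^2)^{1/2},\qquad \phi_j=t-\tau_j(X(t,x)),\qquad d_j=|\phi_j|,\qquad d=\min_jd_j .
\]
Then $a=U_1\phi_1\cdots\phi_k$, with $U_1^{\pm1}$ bounded in $C^1$. The $\phi_j$ are Lipschitz and $d_j\le Cr$.

Let $C_0=4A+1$. For small $\delta$ and $\eta_0$ we have $|\gamma|\le1/(4C_0)$, so $|X-x|\le|t|/(4C_0)$. It follows that $|\pa_t\phi_j-1|\le1/2$, and that
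\begin{equation}\label{sect}
|X|\asymp|x|\asymp r\ \text{ if }|t|\le2C_0|x|,\qquad d_j\asymp r\ \text{ if }|t|\ge C_0|x|.
\end{equation}
From now on $\nabla$ denotes the gradient in $(t,x)$. Derivatives of Lipschitz functions are taken almost everywhere.

\section{Time functions}

For $\lambda$ large, let $\rho=\rho(t,x,\lambda)$ be the positive root of $\lambda^2\rho^2\prod_j(d_j+\rho)=1$. Set
\[
f_j=d_j+\rho,\qquad F=f_1\cdots f_k=(\lambda\rho)^{-2}.
\]
We may suppose that $F\le1$ on $Q$. Logarithmic differentiation gives
\[
\Bigl(\frac2\rho+\sum_j\frac1{f_j}\Bigr)|\nabla\rho|\le C\sum_j\frac1{f_j}.
\]
Together with the factorization of $a$, this yields
\begin{equation}\label{rho}
\lambda^{-1}\le\rho\le\lambda^{-2/(k+2)},\qquad|\nabla\rho|\le C,
\end{equation}
\begin{equation}\label{aF}
|a|\le C\frac{d}{d+\rho}\,F,\qquad|\nabla a|+|\nabla F|\le C\frac F\rho .
\end{equation}

The next inequality allows us to replace $|a|$ by $F$ in the energy.

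\begin{lem}\label{key}
For fixed $x$ and $v\in C^1([-2\delta,2\delta])$ we have
\[
\int Fv^2\,dt\le C\int\Bigl(\lambda^{-2}v_t^2+\frac{a^2}Fv^2\Bigr)dt .
\]
\end{lem}

\begin{proof}
By \eqref{rho} we can divide $[-2\delta,2\delta]$ into intervals $I$ on which $\rho\asymp|I|$, and hence $F\asymp(\lambda|I|)^{-2}$. Let $I'\subset I$ be the set where $d_j\ge|I|/(8k)$ for all $j$. Since $\pa_t\re\phi_j\ge1/2$, we have $|I'|\ge|I|/2$. On $I'$ we have $d_j\asymp f_j$, so $|a|\asymp F$. Multiply the Poincar\'e inequality
\[
\int_Iv^2\le C|I|^2\int_Iv_t^2+C\int_{I'}v^2
\]
by $(\lambda|I|)^{-2}$ and sum over $I$.
\end{proof}

\section{Scaling field and multiplier}

\subsection{The scaling field}

Set
\[
\omega=\frac1{|\log r|},\qquad\theta_j=\min\Bigl(\Theta,\frac{\log d_j}{\log r}\Bigr),\qquad\theta=\max_j\theta_j .
\]
These functions satisfy
\begin{equation}\label{theta}
0\le\theta_j\le\Theta,\qquad0\le\theta-\theta_j\le\omega\log(d_j/d),\qquad|\nabla\theta|\le C\omega/d .
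\end{equation}

\begin{prop}\label{field}
There is a real function $\Gamma_0$ on $Q$, with $\Gamma_0(0)=0$ and Lipschitz constant at most $C$, such that
\begin{equation}\label{G0}
\pa_t\Gamma_0=\theta+O(\omega),\qquad xa_x+\Gamma_0a_t=\sigma_0a,\qquad\sigma_0=\sum_j\theta_j+O(\omega).
\end{equation}
\end{prop}

\begin{proof}
We first work in the sector $|t|\le2C_0|x|$, where $r\asymp|X|$. By \eqref{pu1},
\begin{equation}\label{euler}
\begin{gathered}
(x\pa_x+t\pa_t)\phi_j=\phi_j+O(r^{1+\alpha}),\qquad r|\nabla^2\phi_j|\le Cr^\alpha,\\
(x\pa_x+t\pa_t)X=X+O(r^2).
\end{gathered}
\end{equation}
Define complex functions and vector fields by
\[
\Gamma_j=\frac{\theta\phi_j-x\pa_x\phi_j}{\pa_t\phi_j},\qquad Y_j=x\pa_x+\Gamma_j\pa_t,
\]
so that $Y_j\phi_j=\theta\phi_j$. Consider a point where $d>0$, and let $i$ be an index with $d_i=d$. Since $|\theta-1|d\le C\omega r$, \eqref{euler} gives
\begin{equation}\label{Gi}
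\Gamma_i=t+O(\omega r),\qquad Y_iX=X(1+O(\omega)).
\end{equation}

We claim that for every $j$
\begin{equation}\label{Yi}
Y_i\phi_j=(\theta_j+O(\omega))\phi_j .
\end{equation}
This is clear if $\tau_j\equiv\tau_i$. Otherwise put $D=\phi_j-\phi_i=(\tau_i-\tau_j)(X)$. By \eqref{pu2} and \eqref{Gi} we have $Y_iD=(\kappa_{ij}+O(\omega))D$. Hence
\[
Y_i\phi_j-\theta_j\phi_j=(\theta-\theta_j)\phi_i+(\kappa_{ij}-\theta_j+O(\omega))D .
\]
The first term is at most $\omega d\log(d_j/d)\le\omega d_j$ in modulus. For the second, we have $cr^\Theta\le|D|\le2d_j$ and $\kappa_{ij}=\log|D|/\log r+O(\omega)$. Therefore
\[
|\kappa_{ij}-\theta_j|\le\omega\bigl(C+\log(2d_j/|D|)\bigr),
\]
and the second term is also $O(\omega d_j)$. This proves \eqref{Yi}.

Since $(\Gamma_i-\Gamma_j)\pa_t\phi_j=Y_i\phi_j-\theta\phi_j$, it follows that
\begin{equation}\label{Gij}
|\Gamma_i-\Gamma_j|\le C\omega d_j\bigl(1+\log(d_j/d)\bigr).
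\end{equation}
Now take the average
\[
\tilde\Gamma=\sum_jp_j\Gamma_j,\qquad p_j=d_j^{-2}\Big/\sum_ld_l^{-2}.
\]
It is real, because conjugation permutes the $\phi_j$. We have $p_j\le d^2/d_j^2$ and $|\nabla p_j|\le Cp_j/d$. Thus \eqref{Gij} gives
\begin{equation}\label{Gt}
\tilde\Gamma=\Gamma_i+O(\omega d),\qquad\sum_j\Gamma_j\nabla p_j=\sum_j(\Gamma_j-\Gamma_i)\nabla p_j=O(\omega).
\end{equation}
By \eqref{theta} and \eqref{euler},
\[
\nabla\Gamma_j=O(1+\omega d_j/d),\qquad\pa_t\Gamma_j=\theta+O(\omega d_j/d).
\]
Consequently $\nabla\tilde\Gamma=O(1)$ and $\pa_t\tilde\Gamma=\theta+O(\omega)$.

By \eqref{Gt}, $\tilde\Gamma$ extends continuously across the finitely many curves where $d=0$, so it is Lipschitz. Moreover, \eqref{Yi} remains true with $Y_i$ replaced by $x\pa_x+\tilde\Gamma\pa_t$. Summing logarithmic derivatives, we obtain \eqref{G0} for $\tilde\Gamma$.

In the region $|t|\ge C_0|x|$ we have $\theta_j=1+O(\omega)$, $|a|\asymp r^k$ and $|\nabla a|\le Cr^{k-1}$. By Taylor's formula, $xa_x+ta_t=(k+O(r))a$. So \eqref{G0} holds there with $t$ in place of $\Gamma_0$. On the overlap of the two regions, $\tilde\Gamma-t=O(\omega r)$. We may therefore glue $\tilde\Gamma$ and $t$ by a cut-off function of $t/x$, and \eqref{G0} is preserved.
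\end{proof}

Using \eqref{G0} for $|t|\le C_0|x|$ and \eqref{sect} elsewhere, we get $|a_x|\le C(|a_t|+|a|/r)$. If $k\ge2$ then $|a|\le Cr^2$, and if $k=1$ then $|a_t|\ge c$. In both cases
\begin{equation}\label{ax}
a_x^2\le C(a_t^2+|a|).
\end{equation}

\subsection{The multiplier}

Fix an even real function $\psi\in C_0^\infty(\{1/2<|\xi|<2\})$ with $\int_0^\infty\psi^2\,d\xi/\xi=1$. Put $\psi_\lambda=\psi(D_x/\lambda)$, and let $\tilde\psi_\lambda$ be the spectral projection on $\lambda/4\le|\xi|\le4\lambda$. Let $\chi\in C_0^\infty(-2\delta,2\delta)$ be equal to $1$ near $[-\delta,\delta]$. For a real $w\in C_0^\infty$ supported in $\{|t|,|x|\le\delta\}$, set
\[
w_\lambda=\chi(x)\psi_\lambda w,\qquad\cR^2=\sum_{j=0}^2\int\|\pa_t^jw(t,\cdot)\|^2_{H^{-8}(\R)}\,dt .
\]

We use three large parameters $S$, $N$ and $\lambda_0$, chosen in this order. For $\Lambda\ge\lambda_0$ define
\[
\nu(\lambda)=\min\bigl(1,(\Lambda/\lambda)^S\bigr),\qquad dm=\nu(\lambda)\lambda^{-2}d\lambda\quad\text{on }[\lambda_0,\infty).
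\]
For $|x|\le2\delta$ put
\[
b=N^{-1}\sinh(Nx),\qquad\beta=b'=\cosh(Nx),
\]
and extend $b$ to a function in $C_0^\infty(\R)$. We write $\|\cdot\|$ for the norm in $L^2(\R^2)$, and $\|u\|_\beta^2=\iint_Q\beta u^2$.

Constants never depend on $w,\lambda,\Lambda$, and their dependence on $S,N,\lambda_0$ is shown by subscripts. The letter $\cN$ denotes any quantity bounded in modulus by $C_{S,N,\lambda_0}\cR^2$. By pseudolocality, replacing $\psi_\lambda w$ by $w_\lambda$ below produces only terms of this kind. The same holds for all contributions of frequencies $\lambda\le8\lambda_0$.

We use the Weyl calculus in $x$, with $t$ as a parameter (\cite{Ho}, Chapter 18). The multiplier is
\[
M_\lambda=\op(\mu_\lambda),\qquad\mu_\lambda(x,\xi)=b(x)\,\xi\,\psi(\xi/\lambda)^2 .
\]
It is self-adjoint and commutes with $\pa_t$. Also
\[
P=-\pa_t^2+\op(a\xi^2+c_2)+i\op(c_1a\xi),
\]
with a real function $c_2$. The Weyl symbol of a commutator contains only odd order terms of the expansion, and that of an anticommutator only even order terms. Hence
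\begin{equation}\label{comm}
\begin{split}
2\im(Pw,M_\lambda w)={}&\bigl(\op(\{a\xi^2,\mu_\lambda\}+2c_1a\xi\mu_\lambda)w,w\bigr)\\
&+O\bigl(C_N\|\tilde\psi_\lambda w\|^2\bigr)+\cN .
\end{split}
\end{equation}
Up to errors of the same form, for a real coefficient $c(t,x)$,
\[
\bigl(\op(c\,\xi^2\psi(\xi/\lambda)^2)w,w\bigr)=\iint c\,(\pa_xw_\lambda)^2 .
\]
The Poisson bracket is
\[
\{a\xi^2,\mu_\lambda\}=2\beta a\,\xi^2\psi(\xi/\lambda)^2+ba_x\,\xi^2\lambda^2\pa_\lambda\bigl(\lambda^{-1}\psi(\xi/\lambda)^2\bigr).
\]

We integrate \eqref{comm} against $dm$. In the last term of the bracket we integrate by parts in $\lambda$. Here $-\lambda\nu'$ equals $S\nu$ for $\lambda>\Lambda$ and vanishes for $\lambda<\Lambda$, and the boundary term at $\lambda_0$ is of type $\cN$. Put
\[
\mathscr W=\int\|w_\lambda\|^2dm,\qquad\mathscr P=\int\lambda^2\|\tilde\psi_\lambda Pw\|^2dm .
\]
We have $\int\|\tilde\psi_\lambda w\|^2dm\le C_S\mathscr W+\cN$ and $|b|\le\beta/N$. We obtain
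\begin{equation}\label{flux}
\begin{split}
2\int I_1\,dm\le{}&S\int_{\lambda>\Lambda}I_2\,dm+\frac CN\int\bigl\||a|^{1/2}\pa_xw_\lambda\bigr\|_\beta^2\,dm\\
&+C_{S,N}(\mathscr W+\mathscr P)+\cN,
\end{split}
\end{equation}
where
\[
I_1=-\iint\beta a\,(\pa_xw_\lambda)^2,\qquad I_2=\iint ba_x(\pa_xw_\lambda)^2 .
\]

\section{Estimate of the terms in \eqref{flux}}

In this section $\lambda\ge\lambda_0$ is fixed and $u=w_\lambda$. The energy of $u$ is
\[
E=\|u_t\|_\beta^2+\|F^{1/2}u_x\|_\beta^2+\|\rho^{-1}u\|_\beta^2 .
\]
With $\ell=\lambda_0^{-2/(k+2)}$ we have $\rho\le\ell$, so $\|u\|_\beta^2\le\ell^2E$. For real Lipschitz functions $\mu$ and $\Gamma$, integration by parts gives
\begin{align}
\iint\mu u\,P_0u&=\iint\bigl[\mu(u_t^2+au_x^2)+\mu_tuu_t+a\mu_xuu_x\bigr],\label{L}\\
2\iint\Gamma u_tP_0u&=\iint\bigl[\Gamma_tu_t^2-(\Gamma a)_tu_x^2+2a\Gamma_xu_xu_t\bigr].\label{V}
\end{align}

Let $\lambda_0$ be so large, in terms of $N$, that $|\beta'|\le\lambda_0$. By \eqref{rho}, each of the weights $W=\beta$ and $W=\beta F$ satisfies on $Q$
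\[
W(t,x)\le C\,W(t,x')(1+\lambda|x-x'|)^3 .
\]
By Schur's test, an operator $\varphi(D_x/\lambda)$ with $\varphi\in C_0^\infty$ is then bounded on $L^2(Q,W)$, uniformly in $N$, $\lambda$ and $\delta$. As $\psi_\lambda w$ has its spectrum in $|\xi|\asymp\lambda$, we deduce
\begin{equation}\label{FL}
\|\rho^{-1}u\|_\beta^2\le C\|F^{1/2}u_x\|_\beta^2+\cN,\qquad\lambda^{-2}\|u_{tx}\|_\beta^2\le C\|u_t\|_\beta^2+\cN .
\end{equation}

\subsection{Estimate of $I_1$}

\begin{prop}\label{pI1}
If $\delta$ is small, there is $c_*>0$ such that, for $\lambda_0$ large in terms of $N$,
\[
c_*E\le I_1+C\|P_0u\|_\beta\|u\|_\beta+\cN .
\]
\end{prop}

\begin{proof}
Lemma \ref{key} applied to $v=u_x$, together with \eqref{FL}, gives
\[
E\le C\|u_t\|_\beta^2+C\|aF^{-1/2}u_x\|_\beta^2+\cN .
\]
Use \eqref{L} with $\mu=\beta a/F$. By \eqref{aF} we have $|\mu|\le C\beta$, and $|\nabla\mu|\le C\beta/\rho$ once $N\ell\le1$. Therefore
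\[
\|aF^{-1/2}u_x\|_\beta^2\le C\|u_t\|_\beta E^{1/2}+C\sup_QF^{1/2}\,E+C\|P_0u\|_\beta\|u\|_\beta .
\]
The constants do not depend on $\delta$, and $\sup_QF\le C(\delta+\ell)^k$. For small $\delta$ and $\ell$ we get
\[
E\le C\|u_t\|_\beta^2+C\|P_0u\|_\beta\|u\|_\beta+\cN .
\]
Finally, \eqref{L} with $\mu=\beta$ gives
\[
\|u_t\|_\beta^2\le I_1+CN\ell E+\|P_0u\|_\beta\|u\|_\beta,
\]
and we take $N\ell$ small.
\end{proof}

From now on $\delta$ is fixed. Notice that it does not depend on $S$.

\subsection{Estimate of $I_2$}

In \eqref{flux} the term $I_2$ carries the arbitrarily large factor $S$. We therefore need an upper bound with an arbitrarily small constant.

\begin{prop}\label{pI2}
Let $\ep>0$ be small. If $N$ is large in terms of $\ep$, and $\lambda_0$ is large in terms of $\ep$ and $N$, then
\[
I_2\le C\ep E+C_\ep\|P_0u\|_\beta\bigl(N^{-1}\|u_t\|_\beta+\|u\|_\beta\bigr),
\]
with $C$ independent of $\ep$.
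\end{prop}

\begin{proof}
{\it Step 1. Truncation of the scaling field.} Choose a smooth non-increasing function $\vartheta$ with $|y\vartheta'(y)|\le\ep$, such that $\vartheta(y)=1$ for $y\le1/\ep$ and $\vartheta(y)=0$ for $y\ge M_\ep$. Let $\eta=(\ep/M_\ep)^2$, and let $\chi_1\in C_0^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. Set
\[
\Gamma=\vartheta(r/|x|)\,\chi_1(a/\eta)\,\Gamma_0 .
\]
Then $|\Gamma|\le CM_\ep|x|$, $|\nabla\Gamma|\le C_\ep$, and $|a|\le2\eta$ on the support of $\Gamma$.

Where $\vartheta(r/|x|)\ne1$ we have $|xa_x|\le C\ep|a|$, by \eqref{sect}. Where $\chi_1(a/\eta)\neq1$ we have $|a|\ge\eta$. So \eqref{G0} gives $xa_x+\Gamma a_t=\sigma a$ with $|\sigma|\le C_\ep$. Equivalently,
\begin{equation}\label{dec}
xa_x=\mu a-(\Gamma a)_t,\qquad\mu=\sigma+\Gamma_t .
\end{equation}

Fix $\delta_1=\delta_1(\ep)>0$ so small that $|a|\le\eta$ and $\omega\le\ep$ for $r\le M_\ep\delta_1$. We call $\{|x|\le\delta_1\}$ the inner zone. In it $\Gamma=\vartheta(r/|x|)\Gamma_0$, and Proposition \ref{field} gives
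\begin{equation}\label{inner}
\Gamma_t\ge-C\ep,\qquad|\Gamma_x|\le CM_\ep,\qquad\mu=\vartheta(r/|x|)\Bigl(\theta+\sum_j\theta_j\Bigr)+O(\ep).
\end{equation}

{\it Step 2. Regularization at the scale $\rho$.} For $0\le s\le\ell$, let $\theta_j^s$ and $\theta^s$ be defined like $\theta_j$ and $\theta$, with $d_j+s$ and $r+s$ in place of $d_j$ and $r$. Put
\[
\mu^s=\vartheta\Bigl(\frac{r+s}{|x|}\Bigr)\Bigl(\theta^s+\sum_j\theta_j^s\Bigr)\ge0 .
\]
In the inner zone, $r+s\le M_\ep\delta_1$ on the support of $\mu^s$. Hence in that zone
\[
|\pa_s\mu^s|+|\pa_t\mu^s|\le\frac{C\ep}{d+s},\qquad|\pa_x\mu^s|\le\frac{CM_\ep}{d+s}.
\]
Outside it the same bounds hold with constants $C_\ep$.

Let $\bar\mu$ be the value of $\mu^s$ at $s=\rho(t,x)$. Thus $\bar\mu$ is defined with the time functions $f_j$ in place of the distances $d_j$. In the inner zone
\[
|\bar\mu-\mu^0|\le C\ep\log(1+\rho/d),\qquad\mu=\mu^0+O(\ep).
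\]
The function $\frac d{d+\rho}\log(1+\rho/d)$ is bounded. So \eqref{rho} and \eqref{aF} give, in the inner zone,
\begin{equation}\label{mubar}
|(\mu-\bar\mu)a|\le C\ep F,\qquad|\bar\mu_t|\le\frac{C\ep}\rho,\qquad|\bar\mu_x|\le\frac{CM_\ep}\rho .
\end{equation}
There we also have $|a|\le\eta$ on the support of $\bar\mu$.

{\it Step 3. The identity.} Let $q=b/x$. Then
\[
0<q\le\beta,\qquad|xq'|\le\beta,\qquad|q'|\le N\beta,
\]
and $q\le\beta/(N\delta_1)$ outside the inner zone. Multiply \eqref{dec} by $qu_x^2$ and integrate. Then apply \eqref{V} with $q\Gamma$ and \eqref{L} with $q\bar\mu$. We find
\begin{align*}
I_2={}&\iint q\Bigl[-(\bar\mu+\Gamma_t)u_t^2+(\mu-\bar\mu)au_x^2-\bar\mu_tuu_t-2a\Gamma_xu_xu_t-a\bar\mu_xuu_x\Bigr]\\
&-\iint q'a\,u_x\bigl(2\Gamma u_t+\bar\mu u\bigr)+\iint q\bigl(2\Gamma u_t+\bar\mu u\bigr)P_0u .
\end{align*}

Consider the first integral. Outside the inner zone it contributes at most $C_\ep(N\delta_1)^{-1}E$, which is less than $\ep E$ for large $N$. In the inner zone its first three terms are bounded above by $C\ep E$, by \eqref{inner}, \eqref{mubar} and $\bar\mu\ge0$. In its last two terms we have $|a|\le C\eta^{1/2}F^{1/2}$, so they contribute at most $CM_\ep\eta^{1/2}E=C\ep E$.

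In the second integral, $|q'\Gamma|\le CM_\ep\beta$ and $|q'\bar\mu|\le CN\beta$. It is therefore at most $C(M_\ep\eta^{1/2}+N\ell)E$, which is at most $C\ep E$ for large $\lambda_0$.

In the third integral, $|q\Gamma|\le CM_\ep|b|\le CM_\ep\beta/N$ and $|q\bar\mu|\le C\beta$. This completes the proof.
\end{proof}

\subsection{Estimate of $a_xu_x$}

Take $\Gamma=\beta a_t$ in \eqref{V}. The term $(\Gamma a)_t$ equals $\beta(a_t^2+aa_{tt})$, and $|\Gamma_x|\le CN\beta$. Using \eqref{ax}, we obtain
\begin{equation}\label{axu}
\|a_xu_x\|_\beta^2\le CNE+C\|P_0u\|_\beta E^{1/2}.
\end{equation}

\section{The error terms and the energy inequality}

Write $E_\lambda$ for the energy of $w_\lambda$, and set
\[
\mathscr E=\int E_\lambda\,dm,\qquad\mathscr G=\int\|P_0w_\lambda\|_\beta^2\,dm .
\]
Both are finite, since $w$ is smooth. Recall that $\mathscr W\le\ell^2\mathscr E$.

\begin{lem}\label{lG}
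If $\lambda_0$ is large in terms of $S$ and $N$, then
\[
\mathscr G\le C_SN\mathscr E+C_{S,N}\mathscr P+\cN .
\]
\end{lem}

\begin{proof}
Let $\varphi(\xi)=\xi\psi'(\xi)$. The calculus gives
\[
P_0\psi_\lambda w=\psi_\lambda Pw+\varphi(D_x/\lambda)\,a_x\pa_xw-\psi_\lambda c_1a\,\pa_xw+R_\lambda w,
\]
with $\|R_\lambda w\|^2\le C\|\tilde\psi_\lambda w\|^2+\cN$.

In the second and third terms insert $w=\int_0^\infty\psi_{\lambda'}^2w\,d\lambda'/\lambda'$. Up to $\cN$, only the range $\lambda/8\le\lambda'\le8\lambda$ contributes. Move one factor $\psi_{\lambda'}$ to the left of $a_x\pa_x$ and of $c_1a\pa_x$. The commutators are bounded on $L^2$, and the Fourier multipliers are uniformly bounded for the weight $\beta$, as noted before \eqref{FL}. Since $\nu(\lambda)\le8^S\nu(\lambda')$, integration against $dm$ gives
\[
\mathscr G\le C_S\int\|a_x\pa_xw_\lambda\|_\beta^2\,dm+C_S\mathscr E+C_{S,N}(\mathscr W+\mathscr P)+\cN .
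\]
By \eqref{axu} the integral is at most $CN\mathscr E+C\mathscr G^{1/2}\mathscr E^{1/2}$. The lemma follows when $\ell$ is small.
\end{proof}

Insert Propositions \ref{pI1} and \ref{pI2} in \eqref{flux}. This gives
\begin{align*}
2c_*\mathscr E\le{}&\Bigl(CS\ep+\frac CN+C_{S,N}\ell^2\Bigr)\mathscr E+C_\ep S\Bigl(\frac1N+\ell\Bigr)\mathscr G^{1/2}\mathscr E^{1/2}\\
&+C_{S,N}\mathscr P+\cN .
\end{align*}
By Lemma \ref{lG}, the second term contributes at most $C_{S,\ep}(N^{-1/2}+N^{1/2}\ell)\mathscr E$, plus terms already present.

Given $S$, choose $\ep$ with $CS\ep\le c_*/2$, then $N$ large, and then $\lambda_0$ large. All these parameters now depend only on $S$. We have proved that for every $S$ and every $\Lambda\ge\lambda_0(S)$
\begin{equation}\label{final}
\mathscr E\le C_S\bigl(\mathscr P+\cR^2\bigr).
\end{equation}
The order $-8$ in the definition of $\cR$ does not depend on $S$. Neither does the number of derivatives of the coefficients that we have used, because the calculus was applied only at fixed $\lambda$, with the fixed function $\psi$.

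\section{A priori estimate and right inverse}

From now on $\|\cdot\|_s$ is the norm in $H^s(\R^2)$. We denote by $\Pi_\Lambda$ the projection on the frequencies $\zeta=(\tau,\xi)$ with $|\zeta|\le\Lambda$, and by $\Pi^x_\Lambda$ the projection on $|\xi|\le\Lambda$.

\begin{thm}\label{apriori}
There is $\delta_2>0$ with the following property. For every $\ep>0$ there is $C_\ep$ such that
\begin{equation}\label{ap}
\|\Pi_\Lambda w\|_0\le C_\ep\Lambda^2\bigl(\|\Pi_{\Lambda^{1+\ep}}L^*w\|_0+\|w\|_{-6}\bigr)
\end{equation}
for all $L\in\U$, $\Lambda\ge1$ and $w\in C_0^\infty(B_{\delta_2})$.
\end{thm}

\begin{proof}
The estimate is trivial for bounded $\Lambda$. So we may assume that $\Lambda$ is large, $\ep\le1$ and $w$ is real.

Take $S=22(1+1/\ep)$ in \eqref{final}. For $\lambda\ge\Lambda^{1+\ep}$ we have $\nu\le\lambda^{-22}$, so this range contributes at most $C\cR^2$ to $\mathscr P$. For $\lambda\le2\Lambda$ we have $\nu\ge2^{-S}$, so $\|\Pi_\Lambda^xw\|_0^2\le C_\ep\Lambda(\mathscr E+\cR^2)$. Hence
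\begin{equation}\label{aniso}
\|\Pi_\Lambda^xw\|_0\le C_\ep\Lambda^2\bigl(\|\Pi^x_{4\Lambda^{1+\ep}}Pw\|_0+\cR\bigr).
\end{equation}

Next let $w$ be supported in $\{|t|,|x|\le\delta/2\}$. Let $\pi(\zeta)$ be a real even symbol of order $0$ which, for large $|\zeta|$, equals $1$ when $|\tau|\le|\xi|$ and $0$ when $|\tau|\ge2|\xi|$. Let $\chi_0\in C_0^\infty(\{|t|,|x|<\delta\})$ be equal to $1$ near $\{|t|,|x|\le\delta/2\}$, and put $W=\chi_0\pi(D)w$.

We may assume that $|a|\le1/2$, so that $P$ is elliptic for $|\tau|\ge\frac9{10}|\xi|$. The microlocal parametrix gives
\[
w-W=A_1Pw+R_1w,\qquad PW=A_2Pw+R_2w .
\]
Here $A_1$ and $A_2$ have order at most $0$, the symbol of $A_2$ is supported in $|\tau|\le3|\xi|$, and $R_1,R_2$ are bounded from $H^{-6}$ to $L^2$. It follows that
\[
\|\Pi_\Lambda A_1f\|_0+\|\Pi^x_\Lambda A_2f\|_0\le C\|\Pi_{C\Lambda}f\|_0+C\|f\|_{-8}.
\]
The quantity $\cR$ formed with $W$ is at most $C\|w\|_{-6}$, and so is $\|Pw\|_{-8}$. Applying \eqref{aniso} to $W$, we get \eqref{ap} for $P$, with $C\Lambda^{1+\ep}$ in place of $\Lambda^{1+\ep}$.

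Finally, $P$ was obtained from $L^*$ by a diffeomorphism and by multiplications by non-vanishing functions. Let $\mathcal A$ be one of these operations or its inverse, localized near $0$. It is bounded on $H^{-6}$, and non-stationary phase gives
\[
\|\Pi_\Lambda\mathcal Af\|_0\le C\|\Pi_{C\Lambda}f\|_0+C\|f\|_{-8}.
\]
So the estimate carries over to $L^*$. Since $\ep$ is arbitrary and $\Lambda$ is large, the factor $C$ in the cut-off may be dropped.
\end{proof}

Let $\|L\|_s$ be $1$ plus the sum of the $H^s(B_R)$ norms of $\gamma,a_0,\dots,a_4$.

\begin{thm}\label{inv}
There is $\delta_*>0$ such that every $L\in\U$ has a linear operator $\Psi_L:H^\infty(\R^2)\to H^\infty(\R^2)$ with $L\Psi_Lf=f$ in $B_{\delta_*}$ and
\[
\|\Psi_Lf\|_s\le C_s\bigl(\|f\|_{s+6}+\|L\|_{s+14}\|f\|_5\bigr),\qquad s=0,1,2,\dots
\]
The constants $C_s$ do not depend on $L$.
\end{thm}

\begin{proof}
{\it Step 1. A parametrix.} Choose $\ep_j\to0$ so slowly that $C_{\ep_j}\le C2^j$ in \eqref{ap}. Put $\Lambda_j=2^{j(1+\ep_j)}$, so that $\Lambda_j^s\le C_s2^{j(s+1)}$ for every $s\ge0$.

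Write $f=\sum_{j\ge0}f^j$, where $f^0=\Pi_1f$ and $f^j=(\Pi_{2^j}-\Pi_{2^{j-1}})f$. For $w\in C_0^\infty(B_{\delta_2})$, Theorem \ref{apriori} gives
\[
|(f^j,w)|\le C2^{3j}\|f^j\|_0\bigl(\|\Pi_{\Lambda_j}L^*w\|_0^2+\|w\|_{-6}^2\bigr)^{1/2}.
\]
By the Riesz representation theorem there are $v_j=\Pi_{\Lambda_j}v_j$ and $e_j\in H^6$, depending linearly on $f$, such that
\[
f^j=Lv_j+e_j\ \text{ in }B_{\delta_2},\qquad\|v_j\|_0+\|e_j\|_6\le C2^{3j}\|f^j\|_0 .
\]
Take $\chi_2\in C_0^\infty(B_{\delta_2})$ equal to $1$ on $B_{\delta_2/2}$. Define
\[
Gf=\sum_jv_j,\qquad\mathcal Ef=\sum_j\chi_2e_j .
\]
Then $LGf=f-\mathcal Ef$ in $B_{\delta_2/2}$, and $\|Gf\|_s\le C_s\|f\|_{s+5}$.

Let $s\ge6$. For the low frequencies of $\chi_2e_j$ we have
\[
\|\Pi_{2\Lambda_j}\chi_2e_j\|_s\le C_s\Lambda_j^{s-6}2^{3j}\|f^j\|_0\le C_s2^{j(s-2)}\|f^j\|_0 .
\]
For the high frequencies we use $\chi_2e_j=\chi_2f^j-\chi_2Lv_j$. If $y=\Pi_\Lambda y$, then only the frequencies $|\zeta|>\Lambda$ of a coefficient $c$ contribute to $(1-\Pi_{2\Lambda})(cy)$. Young's inequality gives
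\[
\|(1-\Pi_{2\Lambda})(cy)\|_s\le C_s\Lambda^{-6}\|c\|_{s+8}\|y\|_0 .
\]
Therefore
\[
\|(1-\Pi_{2\Lambda_j})\chi_2e_j\|_s\le C_s\|L\|_{s+8}\Lambda_j^{-4}2^{3j}\|f^j\|_0\le C_s\|L\|_{s+8}2^{-j}\|f^j\|_0 .
\]
Summing over $j$, we obtain
\begin{equation}\label{E}
\|\mathcal Ef\|_s\le C_s\bigl(\|f\|_{s-1}+\|L\|_{s+8}\|f\|_0\bigr),\qquad s\ge6 .
\end{equation}

{\it Step 2. Removal of the remainder.} The line $T=0$ is non-characteristic. So for $e\in H^6\subset C^{4,1/2}$ there is a unique polynomial $v$ of degree at most $6$, divisible by $T^2$, such that the $4$-jet of $e-Lv$ vanishes at $0$. Put $Je=\chi_2v$. Then $\|Je\|_s\le C_s\|e\|_6$.

Let $\chi_*=\chi_3(\cdot/\delta_*)$, where $\chi_3\in C_0^\infty(B_2)$ equals $1$ on $B_1$. If $e\in H^6$ has vanishing $4$-jet at $0$, then the embeddings $H^6\subset C^{4,1/2}$ and $H^6\subset W^{5,4}$ give
\[
\|\chi_*e\|_5\le C\delta_*^{1/2}\|e\|_6 .
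\]
Set
\[
G_1=G+J\mathcal E,\qquad\mathcal E_1=\chi_*(1-LJ)\mathcal E .
\]
Then $LG_1f=f-\mathcal E_1f$ in $B_{\delta_*}$. By \eqref{E} with $s=6$, we can fix $\delta_*$ so small that $\|\mathcal E_1f\|_5\le\frac12\|f\|_5$ for all $L\in\U$. For $s\ge6$, \eqref{E} and interpolation give
\[
\|\mathcal E_1f\|_s\le\tfrac12\|f\|_s+C_s\|L\|_{s+8}\|f\|_5 .
\]
Hence the series $h=\sum_{l\ge0}\mathcal E_1^lf$ converges in every $H^s$, and
\[
\|h\|_s\le2\|f\|_s+C_s\|L\|_{s+8}\|f\|_5 .
\]
We take $\Psi_Lf=G_1h$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Prescribe $u=X^2/2$ and $\pa_Tu=0$ on $T=0$. Near the corresponding jet, \eqref{MA} can be solved for $\pa_T^2u$, so it has a formal power series solution. By Borel's theorem there is a smooth $u_0$ such that $\cF(u_0)$ vanishes to infinite order at $0$. At the origin, $u_0=0$, $du_0=0$, $h=1$ and $\gamma=0$. We take $L_0=L_{u_0}$ in Section 2.

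By Lemma \ref{lin}, Theorem \ref{inv} and Moser's inequalities, there are an integer $n\ge17$ and an arbitrarily small $\ep_1>0$ with the following property. If $y\in H^\infty(\R^2)$ and $\|y\|_n\le\ep_1$, then $L_{u_0+y}\in\U$, and its right inverse $\Psi_y$ satisfies
\begin{equation}\label{tame}
\|\Psi_yf\|_s\le C_s\bigl(\|f\|_{s+n}+\|y\|_{s+n}\|f\|_n\bigr),\qquad s\ge0 .
\end{equation}

We use a standard iteration (compare \cite{SR}). We include the details because of the second term in \eqref{err}.

Let $0<\varrho\le\delta_*$, and let $|\cdot|_s$ be the norm in $H^s(B_\varrho)$. Let $\mathcal X$ be an extension operator from $B_\varrho$ to $\R^2$, obtained by rescaling a fixed one. The constants below may depend on $\varrho$, but each is bounded by a power of $1/\varrho$. Starting from $y_0=0$, and with $A_{l+1}=A_l^{3/2}$, define
\[
\cF_l=\cF(u_0+y_l)|_{B_\varrho},\qquad v_l=-\Psi_{y_l}\mathcal X\cF_l,\qquad y_{l+1}=y_l+\Pi_{A_l}v_l .
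\]

As long as $\|y_l\|_n\le\ep_1$, Moser's inequalities, \eqref{tame} and interpolation give
\[
|\cF_l|_s\le C_s(1+\|y_l\|_{s+2}),\qquad\|v_l\|_s\le C_s(1+\|y_l\|_{s+n+2}).
\]
Hence $1+\|y_{l+1}\|_s\le C_sA_l^{n+2}(1+\|y_l\|_s)$ for $s\ge n+2$. Since $A_0\cdots A_{l-1}\le A_l^2$, we get
\begin{equation}\label{high}
1+\|y_l\|_s\le C_s^lA_l^{2n+4}.
\end{equation}
Put $M=2n+5$. If $A_0\ge C_s$ for all $s\le40M$, then $\|y_l\|_s\le A_l^M$ for these $s$.

We show by induction that $\|y_l\|_n\le\ep_1$ and $|\cF_l|_0\le A_l^{-20M}$. Assume this up to the index $l$. By interpolation and \eqref{tame},
\[
|\cF_l|_{2n}\le C|\cF_l|_0^{9/10}|\cF_l|_{20n}^{1/10}\le CA_l^{-17M},\qquad\|v_l\|_n\le CA_l^{-16M}.
\]
For large $A_0$, summing these bounds gives $\|y_{l+1}\|_n\le\ep_1$. Also
\[
\|(1-\Pi_{A_l})v_l\|_2\le A_l^{-33M}\|v_l\|_{33M+2}\le CA_l^{-32M}.
\]
In $B_\varrho$ we have $L_{u_0+y_l}v_l=-\cF_l$. So Taylor's formula and \eqref{err} yield
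\[
|\cF_{l+1}|_0\le C\bigl(\|(1-\Pi_{A_l})v_l\|_2+|\cF_l|_n\|v_l\|_n+\|v_l\|_n^2\bigr)\le CA_l^{-32M}.
\]
For large $A_0$ this is at most $A_l^{-30M}=A_{l+1}^{-20M}$.

Only finitely many constants have entered. All the conditions on $A_0$ are therefore met when $A_0$ is a suitable fixed power of $1/\varrho$ and $\varrho$ is small. Since $\cF(u_0)$ vanishes to infinite order at $0$, the initial condition $|\cF_0|_0\le A_0^{-20M}$ also holds for small $\varrho$. We fix such a $\varrho$, and the induction is complete.

For every $s$, \eqref{high} gives $\|v_l\|_{2s}\le C_s'A_l^M$. Interpolating with $\|v_l\|_0\le CA_l^{-16M}$, we see that $\sum_l\|v_l\|_s<\infty$. Thus $y_l$ converges in $H^\infty$ to a function $y$ with $\|y\|_n\le\ep_1$, and $\cF(u_0+y)=0$ in $B_\varrho$. This proves Theorem \ref{main}.

For $K=K_g$ and $\Phi=|g|(1-|du|_g^2)$, the solution satisfies \eqref{darboux} near the origin. A function with a non-zero value or a non-zero differential at $0$ is of analytic type. By Theorem \ref{tou}, so is a function with a critical point of finite multiplicity at $0$. This proves Corollary \ref{cor}. \qed

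\end{document}
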